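\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\def\C{{\mathbb C}}
\def\CP{{\mathbb C}P}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\chz{c_{\mathrm{HZ}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title[$C^0$-characterization of symplectic volume]{$C^0$-characterization of symplectic volume in dimension four and homeomorphisms that preserve capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}
\thispagestyle{plain}

\begin{abstract}
We prove that a homeomorphism between symplectic four-manifolds that preserves the Hofer--Zehnder capacity also preserves volume.
It is not assumed to be differentiable anywhere, or to be a limit of symplectic maps.
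For this capacity and in this dimension, this answers a question that goes back to the definition of symplectic homeomorphisms by capacities.
The capacity of a single set gives no lower bound for its volume.
We recover volume instead from a Weyl law: the largest number of disjoint topological balls of capacity at least $s$ in a domain is asymptotic to a universal constant times the volume divided by $s^2$.
The main estimate compares Hamiltonians without fast periodic orbits to holomorphic curves of high degree.
We also treat some other capacities, and reduce the corresponding question for the shape invariant to a packing problem for Lagrangian tori.
\end{abstract}

\maketitle

\section{Introduction and main results} \label{sec:intro}
Let $(W_1, \omega_1)$ and $(W_2, \omega_2)$ be symplectic four-manifolds without boundary.
We write $\vol$ for the measure defined by $\frac{1}{2} \omega \wedge \omega$, and $\chz$ for the Hofer--Zehnder capacity.
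An open subset of a four-manifold is called a cell if it is homeomorphic to $\R^4$.
Our main result is the following theorem.

\begin{thm} \label{thm:main}
A homeomorphism $\varphi \colon W_1 \to W_2$ that preserves the Hofer--Zehnder capacity preserves volume.
\end{thm}

The hypothesis $\chz (\varphi (V)) = \chz (V)$ is needed only for small cells $V$.
Definitions are given in section~\ref{sec:packing}, and the proof in section~\ref{sec:volume}.
The theorem follows from a one-sided statement with the optimal constant.

\begin{thm} \label{thm:one-sided}
Let $\varphi \colon W_1 \to W_2$ be continuous and injective, and let $\lambda > 0$.
Suppose that $\chz (\varphi (V)) \ge \lambda \, \chz (V)$ for all small cells $V$.
Then $\vol (\varphi (E)) \ge \lambda^2 \vol (E)$ for every Borel set $E \subset W_1$.
\end{thm}

\begin{cor} \label{cor:rescaling}
A homeomorphism that multiplies the Hofer--Zehnder capacity of small cells by $\lambda$ multiplies volume by $\lambda^2$.
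If $W$ has finite volume, then every homeomorphism $W \to W$ that does not decrease the Hofer--Zehnder capacity of small cells preserves volume.
\end{cor}

These results come from a formula for volume that involves only the topology of the manifold and the function $V \mapsto \chz (V)$.
For an open subset $U$ of $(\R^4, \omega_0)$ and $s > 0$, let $N (U, s)$ be the largest number of pairwise disjoint cells in $U$ of Hofer--Zehnder capacity at least $s$.

\begin{thm} \label{thm:weyl}
There is a universal constant $\kappa$, with $2 \le \kappa \le 4$, such that
	\[ \lim_{s \to 0} s^2 \, N (U, s) = \kappa \vol (U) \]
for every bounded open set $U \subset \R^4$ whose boundary has measure zero.
\end{thm}

It is not evident that $N (U, s)$ is finite.
By a theorem of A.~Abbondandolo, B.~Bramham, U.~Hryniewicz and P.~Salom\~ao \cite{abhs}, there are star-shaped domains in $\R^4$ of arbitrarily small volume whose closed characteristics all have action at least one, and the interior of such a domain is a cell with $\chz \ge 1$.
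For some other capacities the analogous number is indeed infinite (Example~\ref{exa:infinite}).
Finiteness follows from the next theorem, in which $B (R) = \{ z \in \C^2 \mid \pi | z |^2 < R \}$.

\begin{thm} \label{thm:packing}
Let $U_1, \ldots, U_k$ be pairwise disjoint open subsets of $B (R)$, and let $d$ be a positive integer with $k \le d (d + 3) / 2$.
Then
	\[ \chz (U_1) + \cdots + \chz (U_k) \le d \, R. \]
In particular, this sum is at most $R \sqrt{2 k}$.
\end{thm}

I.~Ekeland and H.~Hofer \cite{eh} showed that preservation of capacity characterizes symplectic and anti-symplectic embeddings among the smooth ones.
The condition involves no derivatives, and so it yields a notion of symplectic homeomorphism.
It has been a basic question since then whether such a homeomorphism must preserve volume; see the discussions in \cite[Section~2.2]{hz} and \cite[Section~12.2]{ms}.
The answer is easily seen to be positive for locally Lipschitz maps, for uniform limits of symplectic diffeomorphisms (the symplectic homeomorphisms of \cite{om}), and when the capacity is the Gromov width, which bounds volume from below by its definition.
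None of these arguments applies to a general homeomorphism that preserves $\chz$.
S.~M\"uller \cite{mueller} gave another $C^0$-characterization of symplectic embeddings, by means of the shape invariant, and raised the problem of comparing the resulting notions of symplectic homeomorphism with uniform limits.
That problem was our starting point.
Preservation of volume is the first necessary condition for any such notion to agree with the one in \cite{om}.

Volume is known to be determined by the asymptotics of certain infinite sequences of capacities, namely the ECH capacities \cite{hutchings:qech, chr}, their elementary version \cite{hutchings:alt}, and, up to a universal constant, the capacities of \cite{shibata}.
In Theorem~\ref{thm:main} only one capacity is assumed to be preserved, and it is defined by periodic orbits on arbitrary open sets, with no contact type condition.

The methods have the following sources.
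Holomorphic curves through two constraints were used to bound $\chz$ in \cite{hv, lt, lu}.
Stretching an almost complex structure along a whole interval of energy levels is the adiabatic neck stretching of J.~Fish and Hofer \cite{fh}, and R.~Prasad \cite{prasad} combined it with curves of high degree in $\CP^2$ to study periodic orbits and invariant sets.
We use the same deformation and the same curves, but replace the passage to a limit by an inequality on each level set.
The step from superadditivity and scaling to a Weyl law with a universal constant is a classical one; compare \cite{lmn} and \cite{hutchings:qech}.

Section~\ref{sec:packing} introduces packing numbers and shows that any bound of order $s^{- 2}$ for them implies a Weyl law and the sharp volume inequality.
Section~\ref{sec:curves} proves the area estimate for holomorphic curves, and section~\ref{sec:volume} contains the proofs of the results stated above.
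Section~\ref{sec:other} concerns other capacities and the shape invariant, and states what is not proved here.

\section{Capacities and packing numbers} \label{sec:packing}
Denote by $J_0$ the standard complex structure on $\R^4 = \C^2$, so that $\omega_0 (v, w) = \langle J_0 v, w \rangle$.
The Hamiltonian vector field of a function $H$ is defined by $\omega (X_H, \cdot) = - dH$.
On $\R^4$ this means that $X_H = J_0 \nabla H$.

By a capacity we mean a function $c$ from symplectic four-manifolds without closed components to $[0, \infty]$ that is monotone under symplectic embeddings, satisfies $c (U, a \, \omega) = a \, c (U, \omega)$ for $a > 0$, and is positive on balls.

\begin{dfn}[\cite{hz}] \label{dfn:hz}
A smooth function $H \colon U \to [0, \infty)$ is admissible if it has compact support, equals its maximum on a non-empty open set, and every non-constant periodic orbit of $X_H$ has period greater than one.
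The Hofer--Zehnder capacity $\chz (U)$ is the supremum of $\max H$ over all admissible functions. \qed
\end{dfn}

This is a capacity, and $\chz (B (R)) = R$, see \cite[Chapter~3]{hz}.
A continuous injective map between four-manifolds is open by invariance of domain.
It therefore maps cells to cells and Borel sets to Borel sets.

\begin{dfn} \label{dfn:preserving}
A statement holds for all small cells in $W$ if every point of $W$ has a neighborhood $O$ such that it holds for all cells contained in $O$.
A homeomorphism $\varphi$ preserves the capacity $c$ if $c (\varphi (V)) = c (V)$ for all small cells $V$. \qed
\end{dfn}

If $\varphi$ preserves $c$, then so does $\varphi^{- 1}$.
We will count several kinds of subsets, and the next definition lists the properties that matter.
Let $Q = (0, 1)^4$ be the open unit cube.

\begin{dfn} \label{dfn:packing}
A packing number assigns to each open set $U \subset \R^4$ and each $s > 0$ an element $N (U, s)$ of $\{ 0, 1, 2, \ldots, \infty \}$, in such a way that
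\begin{enumerate}
\item $N (U_1, s) + \cdots + N (U_m, s) \le N (U, s)$ for pairwise disjoint open subsets $U_1, \ldots, U_m$ of $U$,
\item $N (t \, U + v, t^2 s) = N (U, s)$ for all $t > 0$ and $v \in \R^4$, and
\item $N (Q, s) \ge 1$ for some $s$.
\end{enumerate}
Its density is $\kappa = \sup_{s > 0} s^2 N (Q, s) \in (0, \infty]$. \qed
\end{dfn}

\begin{exa} \label{exa:capacity}
For a capacity $c$, let $N_c (U, s)$ be the supremum of the integers $k$ for which $U$ contains $k$ pairwise disjoint cells $V_i$ with $c (V_i) \ge s$.
This is a packing number.
Property (1) is clear, (2) holds because $c (t V + v) = t^2 c (V)$, and (3) holds because $Q$ contains a ball. \qed
\end{exa}

\begin{pro} \label{pro:weyl}
Let $N$ be a packing number of finite density $\kappa$, and let $U \subset \R^4$ be open and bounded.
Then
	\[ \kappa \vol (U) \le \liminf_{s \to 0} s^2 N (U, s) \le \limsup_{s \to 0} s^2 N (U, s) \le \kappa \vol (\overline{U}). \]
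\end{pro}

\begin{proof}
Let $m (t)$ be the number of cubes $t (Q + v)$, $v \in \Z^4$, that are contained in $U$.
The closures of these cubes cover any given compact subset of $U$ once $t$ is small, and therefore $t^4 m (t) \to \vol (U)$ as $t \to 0$.
Fix $\sigma > 0$ and write $s = t^2 \sigma$.
By (1) and (2),
	\[ s^2 N (U, s) \ge t^4 m (t) \cdot \sigma^2 N (Q, \sigma). \]
Letting $t \to 0$ and then taking the supremum over $\sigma$ proves the first inequality.

For the last inequality, choose a cube $Q' = t \, Q + v$ that contains $\overline{U}$.
By (2) and the definition of $\kappa$, we have $s^2 N (Q', s) \le \kappa \, t^4 = \kappa \vol (Q')$ for all $s$.
Hence by (1),
	\[ s^2 N (U, s) \le \kappa \vol (Q') - s^2 N (Q' \setminus \overline{U}, s). \]
Now apply the first inequality to the open set $Q' \setminus \overline{U}$.
\end{proof}

The value of $\kappa$ cancels in the proof of the next proposition.
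For this reason an estimate with an unknown or non-optimal constant leads to an exact statement about volume.

\begin{pro} \label{pro:volume}
Let $N$ be a packing number of finite density, $O \subset \R^4$ be open, and $\varphi \colon O \to \R^4$ be continuous and injective.
Let $\lambda > 0$, and suppose that $N (\varphi (U), \lambda s) \ge N (U, s)$ for all open sets $U \subset O$ and all $s > 0$.
Then $\vol (\varphi (E)) \ge \lambda^2 \vol (E)$ for every Borel set $E \subset O$.
\end{pro}

\begin{proof}
Let $K \subset O$ be compact, and let $U_j$ be its open $1 / j$-neighborhood, where $j$ is so large that $\overline{U}_j \subset O$.
The set $\varphi (U_j)$ is open and bounded, and its closure is $\varphi (\overline{U}_j)$.
By Proposition~\ref{pro:weyl},
\begin{align*}
	\kappa \vol (\varphi (\overline{U}_j)) & \ge \limsup_{s \to 0} \, (\lambda s)^2 N (\varphi (U_j), \lambda s) \\
	& \ge \lambda^2 \liminf_{s \to 0} s^2 N (U_j, s) \ge \lambda^2 \kappa \vol (K).
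\end{align*}
The compact sets $\varphi (\overline{U}_j)$ decrease to $\varphi (K)$, and $0 < \kappa < \infty$.
Thus $\vol (\varphi (K)) \ge \lambda^2 \vol (K)$.
Taking the supremum over compact subsets $K$ of $E$ completes the proof.
\end{proof}

\begin{cor} \label{cor:criterion}
Let $c$ be a capacity for which $N_c$ has finite density.
Let $\varphi \colon W_1 \to W_2$ be continuous and injective, with $c (\varphi (V)) \ge \lambda \, c (V)$ for all small cells $V$.
Then $\vol (\varphi (E)) \ge \lambda^2 \vol (E)$ for every Borel set $E \subset W_1$.
In particular, a homeomorphism that preserves $c$ preserves volume.
\end{cor}

\begin{proof}
Cover $W_1$ by countably many open sets $O_i$ such that $O_i$ and $\varphi (O_i)$ lie in Darboux charts and the hypothesis holds for all cells in $O_i$.
Disjoint cells in $O_i$ of capacity at least $s$ are mapped to disjoint cells of capacity at least $\lambda s$.
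Hence Proposition~\ref{pro:volume} applies to the restriction of $\varphi$ to $O_i$, written in these charts.
Decompose $E$ into disjoint Borel sets $E_i \subset O_i$.
Their images are disjoint, so the inequalities for the sets $E_i$ can be added.
For the last statement, apply the first one to $\varphi$ and to $\varphi^{- 1}$.
\end{proof}

\section{Admissible Hamiltonians and holomorphic curves} \label{sec:curves}
In this section $U \subset \R^4$ is open, and $H$ is an admissible function on $U$ with $\max H > 0$.
We extend $H$ by zero to $\R^4$, which creates no new non-constant orbits, and write $X = X_H$ and $M = \max | X |$.
On the open set where $\nabla H \not= 0$, define
	\[ \alpha = \frac{\langle X, \cdot \rangle}{| X |^2} \quad \text{and} \quad \xi = \{ \nabla H, X \}^\perp. \]
The plane field $\xi$ is $J_0$-invariant and symplectically orthogonal to $\nabla H$ and $X$.
Moreover, $\alpha (X) = 1$, the form $\alpha$ vanishes on $\xi$, and $\ker dH = \R X \oplus \xi$.

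The first lemma says that a loop of period at most one cannot be close to an orbit.
The normalization $\alpha (\dot \gamma) = 1$ is what makes the bound uniform for very short periods.

\begin{lem} \label{lem:loops}
Let $K \subset \R^4$ be a compact set on which $\nabla H \not= 0$.
There is a constant $\epsilon > 0$ such that every smooth loop $\gamma \colon \R / \tau \Z \to K$ with $0 < \tau \le 1$ and $\alpha (\dot \gamma) \equiv 1$ satisfies
	\[ e (\gamma) := \int_0^\tau | \dot \gamma (t) - X (\gamma (t)) |^2 \, dt \ge \epsilon. \]
\end{lem}

\begin{proof}
Choose a smooth compactly supported one-form on $\R^4$ that agrees with $\alpha$ on $K$, and let $C > 0$ be a Lipschitz constant both for this form and for $X$.
Let $\gamma$ be a loop as in the statement, and let $\ell$ be its length.
By the Cauchy--Schwarz inequality, $\ell \le M \tau + \sqrt{\tau \, e (\gamma)}$.
The constant one-form $\alpha_{\gamma (0)}$ integrates to zero over $\gamma$, and thus
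	\[ \tau = \int_0^\tau \left( \alpha_{\gamma (t)} - \alpha_{\gamma (0)} \right) (\dot \gamma (t)) \, dt \le C \ell^2 \le 2 C \tau \left( M^2 \tau + e (\gamma) \right). \]
That is,
\begin{equation} \label{eqn:short}
	M^2 \tau + e (\gamma) \ge \frac{1}{2 C}.
\end{equation}
Next let $\phi^t$ be the flow of $X$.
Since $\int_0^\tau | \dot \gamma - X (\gamma) | \, dt \le \sqrt{e (\gamma)}$, Gronwall's inequality gives
\begin{equation} \label{eqn:gronwall}
	| \gamma (0) - \phi^\tau (\gamma (0)) | = | \gamma (\tau) - \phi^\tau (\gamma (0)) | \le \exp (C) \sqrt{e (\gamma)}.
\end{equation}

Suppose that there is a sequence of such loops $\gamma_j$, of periods $\tau_j$, with $e (\gamma_j) \to 0$.
After passing to a subsequence, $\gamma_j (0) \to x \in K$ and $\tau_j \to \tau \le 1$.
Then $\tau > 0$ by \eqref{eqn:short}, and $\phi^\tau (x) = x$ by \eqref{eqn:gronwall}.
Since $X (x) \not= 0$, the orbit of $x$ is non-constant and has period at most one.
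This contradicts the admissibility of $H$.
\end{proof}

Let $\rho \colon \R^4 \to [1, \infty)$ be a smooth function that equals one outside a compact subset of $\{ \nabla H \not= 0 \}$.
Where $\nabla H \not= 0$, define
\begin{equation} \label{eqn:J}
	J_\rho \nabla H = \rho \, X, \qquad J_\rho X = - \frac{1}{\rho} \nabla H, \qquad J_\rho |_\xi = J_0 |_\xi.
\end{equation}
This agrees with $J_0$ where $\rho = 1$, so it extends by $J_0$ to a smooth almost complex structure on $\R^4$.
It is compatible with $\omega_0$, because it is compatible on each of two symplectically orthogonal planes.

\begin{pro} \label{pro:area}
For every $\delta > 0$ there is a function $\rho$ as above with the following property.
Let $(W, \omega)$ be a symplectic manifold that contains $(U, \omega_0)$ as an open subset, and extend $H$ by zero to $W$.
Let $J$ be a compatible almost complex structure on $W$ that agrees with $J_\rho$ on $\supp H$.
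If $u \colon (\Sigma, j) \to W$ is a $J$-holomorphic map from a closed connected Riemann surface, and $H \circ u$ takes both of the values $0$ and $\max H$, then
	\[ \int_{u^{- 1} (U)} u^* \omega \ge \max H - \delta. \]
\end{pro}

\begin{proof}
By Sard's Theorem, there is a compact set $I \subset (0, \max H)$ of regular values of $H$ whose measure is at least $\max H - \delta$.
The set $K = H^{- 1} (I)$ is compact, is contained in $\supp H$, and contains no critical point of $H$.
Let $\epsilon$ be the constant that Lemma~\ref{lem:loops} provides for $K$, and choose $\rho$ so that $\rho \ge M^2 / \epsilon$ on $K$.

Let $u$ be as in the statement and $f = H \circ u$.
Denote by $I'$ the set of those points of $I$ that are regular values of $f$.
It has the same measure as $I$.
Since $\Sigma$ is closed and connected, $f^{- 1} (h)$ is a non-empty finite union of circles for each $h \in I'$.

We compute $u^* \omega$ at a point of such a circle.
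Let $v \not= 0$ be tangent to the circle.
Then $du (v) \in \ker dH$, so that $du (v) = a X + z$ with $a = u^* \alpha (v)$ and $z \in \xi$.
By \eqref{eqn:J},
	\[ du (- j v) = - J \, du (v) = \frac{a}{\rho} \nabla H - J_0 z, \qquad \text{hence} \qquad df (- j v) = \frac{a \, | X |^2}{\rho}. \]
Since $df \not= 0$ and $df (v) = 0$, it follows that $a \not= 0$.
We may therefore normalize $v$ by $a = 1$.
On the positively oriented basis $(- j v, v)$ we then have
	\[ u^* \omega \, (- j v, v) = \frac{| X |^2}{\rho} + | z |^2 \qquad \text{and} \qquad (df \wedge u^* \alpha) (- j v, v) = \frac{| X |^2}{\rho}. \]
Thus $df \wedge u^* \alpha$ is positive at every point of $f^{- 1} (I')$, and there
\begin{equation} \label{eqn:density}
	u^* \omega = \left( 1 + \frac{\rho \, | z |^2}{| X |^2} \right) df \wedge u^* \alpha \ge \left( 1 + \frac{| z |^2}{\epsilon} \right) df \wedge u^* \alpha.
\end{equation}

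The flow of the normalized vector field $v$ parametrizes each component of $f^{- 1} (h)$.
Composing with $u$ gives a loop $\gamma \colon \R / \tau \Z \to K$ with $\alpha (\dot \gamma) \equiv 1$ and $\dot \gamma - X (\gamma) = z$.
The integral of $(1 + | z |^2 / \epsilon) \, u^* \alpha$ over this component is $\tau + e (\gamma) / \epsilon$.
This number is at least one: either $\tau > 1$, or $e (\gamma) \ge \epsilon$ by Lemma~\ref{lem:loops}.
The form $u^* \omega$ is non-negative on all of $\Sigma$, so \eqref{eqn:density} and integration along the fibers of $f$ yield
	\[ \int_{u^{- 1} (U)} u^* \omega \ge \int_{I'} \left( \int_{f^{- 1} (h)} \left( 1 + \frac{| z |^2}{\epsilon} \right) u^* \alpha \right) dh \ge \max H - \delta. \qedhere \]
\end{proof}

\begin{rmk}
The function $\rho$ depends only on $H$ and $\delta$, and not on the genus or the area of the curve.
Moreover, the area that is detected lies inside $U$.
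The second fact allows us to add the estimates for disjoint open sets, no matter how they are entangled with one another. \qed
\end{rmk}

\section{$C^0$-characterization of volume} \label{sec:volume}
Let $\omega_R$ be the Fubini--Study form on $\CP^2$ for which a line has area $R$.
The complement of a line is symplectically diffeomorphic to $B (R)$.
We use the following existence theorem.
It goes back to M.~Gromov \cite[0.2.B]{gromov}, and also follows from the work of C.~Taubes on the Seiberg--Witten and Gromov invariants.
For the statement in this form, with arbitrary $J$ and arbitrary points, see the proof of the Ball property in \cite{hutchings:alt}.

\begin{thm}[\cite{gromov, hutchings:alt}] \label{thm:curves}
Let $J$ be an $\omega_R$-compatible almost complex structure on $\CP^2$, let $d \ge 1$, and let $p_1, \ldots, p_k$ be points of $\CP^2$ with $k \le d (d + 3) / 2$.
Then there are a closed, possibly disconnected, Riemann surface $\Sigma$ and a $J$-holomorphic map $u \colon \Sigma \to \CP^2$ that is non-constant on every component, passes through $p_1, \ldots, p_k$, and satisfies $\int_\Sigma u^* \omega_R \le d \, R$.
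\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
We may assume that the sets $U_i$ are non-empty.
Let $H_i$ be an admissible function on $U_i$ with $\max H_i > 0$, and let $p_i$ be a point at which it attains its maximum.
Fix $\delta > 0$, and let $J_i$ be the almost complex structure that Proposition~\ref{pro:area} provides for $H_i$ and $\delta$.
Regard $B (R)$ as a subset of $\CP^2$.
The supports of the functions $H_i$ are compact and pairwise disjoint, and the compatible complex structures on a symplectic vector space form a contractible space.
Hence there is an $\omega_R$-compatible almost complex structure $J$ on $\CP^2$ that agrees with $J_i$ near $\supp H_i$ for every $i$.

Let $u \colon \Sigma \to \CP^2$ be a curve as in Theorem~\ref{thm:curves}, and let $\Sigma_i$ be a component of $\Sigma$ whose image contains $p_i$.
(These components need not be distinct.)
The restriction of $u$ to $\Sigma_i$ is non-constant, so it has positive area.
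Since $\omega_R$ is exact on $B (R)$, its image is not contained in $B (R)$.
Therefore $H_i \circ u$ takes both of the values $0$ and $\max H_i$ on $\Sigma_i$, and Proposition~\ref{pro:area} applies.
The sets $u^{- 1} (U_i)$ are pairwise disjoint and $u^* \omega_R \ge 0$, so
	\[ d \, R \ge \int_\Sigma u^* \omega_R \ge \sum_{i = 1}^k \int_{\Sigma_i \cap u^{- 1} (U_i)} u^* \omega_R \ge \sum_{i = 1}^k \max H_i - k \delta. \]
Let $\delta \to 0$, and take the supremum over all admissible functions $H_1, \ldots, H_k$.
This proves the first statement.

If $d$ is the smallest positive integer with $k \le d (d + 3) / 2$, then $k \ge (d - 1) (d + 2) / 2 + 1$.
That is, $d^2 + d \le 2 k$, and the second statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $N$ be the packing number of $\chz$ (Example~\ref{exa:capacity}).
If $B (R)$ contains $k$ disjoint cells of capacity at least $s$, then $k s \le R \sqrt{2 k}$ by Theorem~\ref{thm:packing}.
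Since $\vol (B (R)) = R^2 / 2$, this means that
\begin{equation} \label{eqn:bound}
	s^2 N (B (R), s) \le 2 R^2 = 4 \vol (B (R))
\end{equation}
for all $s > 0$.
The cube $Q$ is contained in a ball, and therefore $N$ has finite density $\kappa$.
The existence of the limit and its value now follow from Proposition~\ref{pro:weyl}, and \eqref{eqn:bound} shows that $\kappa \le 4$.

By a theorem of D.~McDuff and L.~Polterovich \cite{mp}, the ball $B (1)$ contains $m^2$ disjoint symplectically embedded copies of $B (s)$ for every positive integer $m$ and every $s < 1 / m$.
Take $s = 1 / (m + 1)$ and let $m \to \infty$.
This gives $\kappa \vol (B (1)) \ge 1$, that is, $\kappa \ge 2$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and \ref{thm:one-sided}]
By \eqref{eqn:bound}, the packing number of $\chz$ has finite density.
Both theorems are therefore special cases of Corollary~\ref{cor:criterion}.
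\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rescaling}]
For the first statement, apply Theorem~\ref{thm:one-sided} to $\varphi$ with the constant $\lambda$, and to $\varphi^{- 1}$ with the constant $1 / \lambda$.
For the second, Theorem~\ref{thm:one-sided} gives $\vol (\varphi (E)) \ge \vol (E)$ and $\vol (\varphi (W \setminus E)) \ge \vol (W \setminus E)$.
On both sides the two terms add up to the finite number $\vol (W)$, so equality holds.
\end{proof}

\begin{rmk}
By Proposition~\ref{pro:weyl}, every compact set $K \subset \R^4$ satisfies
	\[ \vol (K) = \frac{1}{\kappa} \, \inf_{U \supset K} \, \limsup_{s \to 0} s^2 N (U, s), \]
where $U$ ranges over the bounded open neighborhoods of $K$.
No smooth structure appears on the right hand side once the function $\chz$ is given.
Accordingly, Theorem~\ref{thm:main} shows that two symplectic forms on a topological four-manifold, which may be smooth for different smooth structures, define the same measure whenever they assign the same Hofer--Zehnder capacity to small cells. \qed
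\end{rmk}

The hypothesis in \cite{eh} concerns only the capacities of ellipsoids.
Even round balls suffice to prevent a set of positive measure from being mapped to a null set.

\begin{cor} \label{cor:balls}
Let $O \subset \R^4$ be open, and $\varphi \colon O \to \R^4$ be continuous and injective.
If $\chz (\varphi (B)) \ge \chz (B)$ for every round open ball $B \subset O$, then $\vol (\varphi (E)) \ge (\pi^2 / 64) \vol (E)$ for every Borel set $E \subset O$.
\end{cor}

\begin{proof}
A cube of side $t$ contains a round ball of capacity $s = \pi t^2 / 4$.
Let $U$ be open with compact closure in $O$, and let $m (t)$ be as in the proof of Proposition~\ref{pro:weyl}.
Then $s^2 N (\varphi (U), s) \ge (\pi^2 / 16) \, t^4 m (t)$.
Letting $t \to 0$ gives $\kappa \vol (\varphi (\overline{U})) \ge (\pi^2 / 16) \vol (U)$.
Since $\kappa \le 4$, the claim follows as in the proof of Proposition~\ref{pro:volume}.
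\end{proof}

\section{Other capacities and homeomorphisms that preserve shape} \label{sec:other}
Corollary~\ref{cor:criterion} applies to any capacity with a bound of the form \eqref{eqn:bound}.
We record two further cases.

\begin{pro} \label{pro:other}
Theorems~\ref{thm:main} and \ref{thm:one-sided} remain true if $\chz$ is replaced by
\begin{enumerate}
\item any capacity that is bounded by a constant multiple of $\chz$ on cells in $\R^4$, or
\item any single one of the capacities $c_j$, $j \ge 1$, of \cite{hutchings:alt}, or of the ECH capacities \cite{hutchings:qech}.
\end{enumerate}
\end{pro}

\begin{proof}
If $c \le C \chz$ on cells, then $N_c (U, s) \le N (U, s / C)$, and so $N_c$ has finite density.

Each of the two sequences in (2) consists of capacities and has the following properties, which are proved in the papers cited.
The value of $c_{j k}$ on a disjoint union $V_1 \sqcup \cdots \sqcup V_k$ is at least $c_j (V_1) + \cdots + c_j (V_k)$, and $c_l (B (R)) = d \, R$, where $d$ is the integer with $d^2 + d \le 2 l \le d^2 + 3 d$.
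If $B (R)$ contains $k$ disjoint cells with $c_j \ge s$, it follows that $k s \le R \sqrt{2 j k}$.
Thus $s^2 k \le 2 j R^2$, and the density is again finite.
\end{proof}

Case (1) includes the $\pi_1$-sensitive Hofer--Zehnder capacity, in which only the orbits that are contractible in $U$ are required to be slow.
That capacity agrees with $\chz$ on cells.
On the other hand, finite density is not a consequence of the axioms of a capacity.

\begin{exa} \label{exa:infinite}
Let $c$ be the capacity that is constructed from the shape invariant in \cite{mueller}.
It is at least $a$ on any cell that contains the product of two circles, each enclosing area $a$.
For $2 \le b < b' \le 3$, remove the ray $(0, \infty) \times \{ 0 \} \subset \C^2$ from the shell $\{ b < \pi | z |^2 < b' \}$.
The result is a cell in $B (3)$, and it contains such a product torus with $a = (b + b') / 4 > 1$.
Infinitely many of the intervals $(b, b')$ can be chosen disjoint, and therefore $N_c (B (3), 1) = \infty$. \qed
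\end{exa}

The tori in this example have different periods.
The shape invariant retains more information than the capacity derived from it, and one can count tori with the same periods instead.
For a cell $V$, the shape $I (V, 0) \subset \R^2$ is the set of classes $[\iota^* \beta] \in H^1 (T^2, \R)$, where $\iota \colon T^2 \hookrightarrow V$ is a Lagrangian embedding and $\beta$ is a primitive of the symplectic form.
An embedding $\varphi$ that preserves shape in the sense of \cite{mueller} satisfies $I (V', 0) \subset I (\varphi (V), 0)$ whenever $V'$ is a cell with compact closure in the cell $V$.
The following statement is conditional.

\begin{pro} \label{pro:shape}
Suppose that the number of pairwise disjoint Lagrangian tori in $B (R)$ whose group of periods is $\Z$ is at most $C R^2$, for some constant $C$ and all $R$.
Then no shape preserving topological embedding of symplectic four-manifolds decreases the volume of a Borel set.
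\end{pro}

\begin{proof}
Let $N_I (U, s)$ be the supremum of the number of pairwise disjoint cells $V \subset U$ with $(s, s) \in I (V, 0)$.
This is a packing number, and the hypothesis together with rescaling shows that its density is finite.
Every torus in a cell $V$ lies in a smaller cell with compact closure in $V$.
Hence $I (V, 0) \subset I (\varphi (V), 0)$, and $N_I (\varphi (U), s) \ge N_I (U, s)$ in Darboux charts.
Now apply Proposition~\ref{pro:volume} as in the proof of Corollary~\ref{cor:criterion}.
\end{proof}

\begin{rmk}
We have not proved the hypothesis of Proposition~\ref{pro:shape}, and so we do not settle whether homeomorphisms that preserve shape preserve volume.
Packings by integral Lagrangian tori are studied in \cite{hk, faisal}.
We also do not show that a homeomorphism that preserves $\chz$ is locally a uniform limit of symplectic or anti-symplectic embeddings, and we do not determine $\kappa$. \qed
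\end{rmk}

\begin{rmk}
The arguments of sections~\ref{sec:packing} and \ref{sec:curves} work in every dimension $2 n$, with $s^2$ replaced by $s^n$.
Dimension four is needed for Theorem~\ref{thm:curves}, where the number of points grows quadratically with the area of the curve.
In $\CP^n$ with $n \ge 3$, the index of a curve of degree $d$ is at most linear in $d$, whatever its genus.
Our proof therefore gives no information about volume in higher dimensions. \qed
\end{rmk}

\end{document}
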